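# Counting subtrees: the subcritical phase of the contact process on long-range, scale-free and disordered networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on any graph the mean extinction time of the contact process is at most the generating function of rooted subtrees. It follows that every random graph with independent edges and bounded expected degrees has a subcritical phase. This proves a conjecture of Jahnel, Lüchtrath and Mönch on long-range percolation, in all dimensions. For the standard scale-free graphs on $\mathbb Z^d$ with few long edges we confirm a second prediction of theirs: a subcritical phase exists exactly when the degree has a finite $d$-th moment. We also lower the moment exponent in Klein's 1994 extinction theorem for random environments from more than $4d^2$ to the optimal $d$, and we treat uniform infinite planar maps.

## 1. Problems and results

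In the contact process on a graph, each infected vertex recovers at rate $1$ and infects each neighbour at rate $\lambda$. Let $\tau_o$ be the extinction time when only $o$ is infected initially. Let $\lambda_c$ be the infimum of those $\lambda$ for which $P(\tau_o=\infty)>0$ for some $o$. If degrees are bounded, then $\lambda_c>0$. We ask when this remains true for unbounded degrees.

### What was known

A supercritical Galton–Watson tree has $\lambda_c>0$ exactly when its offspring law has an exponential moment [BNNS, HD]. For graphs that are neither tree-like nor one-dimensional, the available tool was the cumulative merging criterion of Ménard and Singh [MS], which covers random geometric graphs and Delaunay triangulations. To my knowledge, the following three problems were open.

1. **Long-range percolation.** Join $x,y\in\mathbb Z$ independently with probability $|x-y|^{-s}$. Can [C] proved $\lambda_c>0$ for $s>102$. Jahnel, Lüchtrath and Mönch [JLM] and Gomes, Hilário, de Lima and Mountford [GHLM] reached $s>2$, using cut points. The range $1<s\le2$ is posed as open in [GHLM], and [JLM] conjecture that any summable connection function gives $\lambda_c>0$.

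2. **Scale-free graphs in dimension $d\ge2$.** It is predicted in [JLM] that spatial graphs with few long edges have $\lambda_c>0$ if the degree has a finite $d$-th moment. That paper proves extinction results for $d=1$ and, for a lattice Boolean model, the necessity of the moment condition.

3. **Random rates on $\mathbb Z^d$.** Klein [K] proved the existence of an extinction phase when the logarithms of the infection rates and of the mean recovery times have upper tails with a moment of order $\beta>2d^2\big(1+\sqrt{1+1/d}+1/(2d)\big)$. For $d=2$ this is about $19.8$. The known obstruction occurs at exponent $d$ (see [NV] for $d=1$ and [AKN] for the unoriented model). Matching extinction results were known for $d=1$ [L1].

### The general bound

Let $V$ be countable. We allow infection rates $\lambda_{xy}\ge0$ from $x$ to $y$ and recovery rates $\delta_x>0$. For a finite tree $T$ with vertices in $V$, rooted at $o$ and oriented away from $o$, put
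$$w(T)=\prod_{(x,y)\in T}\frac{\lambda_{xy}}{\delta_y}.$$
For a graph, possibly with multiple edges, let $t_n(o)$ be the number of subtrees with $n$ edges that contain $o$. Subtrees need not be induced.

**Theorem 1.**

(a) $E\tau_o\le\delta_o^{-1}\sum_Tw(T)$. On a graph this reads $E\tau_o\le\sum_{n\ge0}t_n(o)\lambda^n$.

(b) On a locally finite graph, $P(\tau_o=\infty)\le n\,t_n(o)\lambda^n$ for every $n\ge1$. In particular, the process dies out if $\lambda\liminf_n t_n(o)^{1/n}<1$.

The idea comes from the *reinforced contact process* used by Komjáthy, Seiler and Valesin [KSV], following [BNNS]. In that process a vertex may recover only when all its descendants are healthy. In [KSV] descendants refer to a fixed spanning tree, and every other edge must join siblings. The new step here is to **make the tree part of the state**. This works on every graph and gives a reversible chain. On regular trees the chain is essentially the model studied by Puha [P].

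### Solutions to the three problems

**Theorem 2 (independent edges).** Join the pairs of a countable set independently with probabilities $p_{xy}$, where $\sum_yp_{xy}\le m$ for all $x$. If $\lambda\le1/(em)$, then $\mathbb E\tau_o\le e$ for every $o$, the mean being over both graph and process. Hence $\lambda_c\ge1/(em)$ almost surely.

The same holds for the random connection model on a Poisson process of intensity $\mu$, with an added root, if its connection function satisfies $\sup_x\int\varphi(x,y)\,\mu(dy)\le m$.

This settles Problem 1, and covers all $s>d$ on $\mathbb Z^d$. For large $m$ the bound is optimal up to the factor $e$, since the $m$-regular tree has $\lambda_c\le1/(m-2)$ [L2].

For Problem 2, let $d\ge2$ and let $|\cdot|$ be the sup norm. The vertex set is either $\mathbb Z^d$ or a unit Poisson process on $\mathbb R^d$ with the origin added. Vertices carry independent uniform marks $U_x\in(0,1)$. Given the marks, pairs are joined independently with probability $\varphi(U_x,U_y,y-x)$, where $\varphi(u,v,z)=\varphi(v,u,-z)$.

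Put $A_1=\{0<|z|<2\}$ and $A_r=\{r\le|z|<2r\}$ for $r=2,4,8,\dots$. Let $D_r$ be the number of neighbours of the origin in $A_r$.

**Theorem 3 (spatial graphs).** Suppose that for some $a,C_0>0$ and all $r$,
$$\mathbb E\big[D_r^{\,d-1}\big]\le C_0\,r^{-d-a}.\tag{1}$$
Then $\lambda_c>0$ almost surely.

The standard scale-free models use the kernel $g(u,v)=(u\wedge v)^{-\gamma}(u\vee v)^{-\gamma'}$, with $\gamma>0$ and $\gamma'\ge0$. Assume that, for some constants $c,C>0$,
$$c\,\mathbf 1\{|z|^d\le c\,g(u,v)\}\le\varphi(u,v,z)\le C\Big(\frac{g(u,v)}{|z|^d}\Big)^{\alpha},\qquad \alpha>2,\quad\gamma+\gamma'<1.\tag{2}$$
The last two conditions express the scarcity of long edges. Taking $\gamma'=0$ gives the hard and soft Boolean models, including the example in [JLM]. Taking $\gamma'=\gamma$ gives scale-free percolation.

**Theorem 4 (the $d$-th moment threshold).** Assume (2) and $d\ge2$.

(a) If $\gamma<1/d$, then $\lambda_c>0$ almost surely, for either vertex set.

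(b) Suppose the vertex set is $\mathbb Z^d$, all lattice edges are present, and $\varphi$ respects the lattice symmetries. If $\gamma\ge1/d$, then $\lambda_c=0$ almost surely.

A vertex with mark $u$ has degree of order $u^{-\gamma}$. So in the setting of (b), $\lambda_c>0$ if and only if $\mathbb E[\deg(0)^d]<\infty$.

For Problem 3, let the nearest-neighbour infection rates on $\mathbb Z^d$ be $\lambda J_{xy}$. Assume that the vectors $(\delta_x,J_{x,x+e_i},J_{x+e_i,x}:i\le d)$ are i.i.d. in $x$, and put
$$X_x=\log^+(1/\delta_x)+\sum_{i=1}^d\log^+\max(J_{x,x+e_i},J_{x+e_i,x}).$$

**Theorem 5 (random environment).**

(a) If $\int_0^\infty\mathbb P(X_0>t)^{1/d}\,dt<\infty$, then $\lambda_c>0$ almost surely. This holds whenever $\mathbb EX_0^\beta<\infty$ for some $\beta>d$.

(b) Let $d\ge2$, $J\equiv1$ and $\delta_x\le1$. If $\limsup_{t\to\infty}t^d\,\mathbb P(X_0>t)>0$, then $\lambda_c=0$ almost surely.

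In the setting of (b), with $\mathbb P(X_0>t)\asymp t^{-\beta}$, a subcritical phase therefore exists exactly when $\beta>d$. Tails between the two conditions, such as $t^{-d}/\log t$, are not decided here.

### Two further consequences

**Theorem 6.**

(a) Almost surely, the uniform infinite planar quadrangulation has $\lambda_c\ge1/18$, and the type I uniform infinite planar triangulation has $\lambda_c\ge1/(16\sqrt3)$.

(b) Let $G$ be connected and locally finite. For some $\Delta$, give each vertex the weight $\rho(x)=\deg(x)\mathbf 1\{\deg(x)>\Delta\}$, and extend $\rho$ additively to sets. Suppose the vertices can be partitioned into finite sets so that distinct parts $F,F'$ satisfy $\operatorname{dist}(F,F')>\min(\rho(F),\rho(F'))^\alpha$. If $\alpha>1$, then $\lambda_c>0$.

Part (b) is the criterion of [MS], which was proved there for $\alpha\ge5/2$.

## 2. Proof of Theorem 1

We use the graphical construction, with arrows $x\to y$ at rate $\lambda_{xy}$ and recovery marks at $x$ at rate $\delta_x$. Fix a finite set $\Lambda\ni o$. Let $\xi^\Lambda_t$ be the contact process restricted to $\Lambda$ and started from $o$.

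Define a process $T_t$ whose states are $\emptyset$ and the trees in $\Lambda$ rooted at $o$ with $w(T)>0$. It starts from the one-vertex tree $\{o\}$ and moves as follows.

- At an arrow $x\to y$ with $x$ in the tree and $y\in\Lambda$ outside it, add $y$ as a child of $x$.
- At a recovery mark at a tree vertex $y$ with no children, delete $y$ and its incoming edge. If $y=o$, the state becomes $\emptyset$.

All other arrows and marks are ignored.

**Domination.** The set $\xi^\Lambda_t$ is always contained in the vertex set of $T_t$. Indeed, after an arrow from an infected vertex, the target lies in the tree. At a recovery mark at $y$, the tree can lose only $y$, which is then healthy.

**Reversibility.** Add a transition $\emptyset\to\{o\}$ at rate $1$. The resulting chain is finite and irreducible. Put $\pi(\emptyset)=1$ and $\pi(T)=w(T)/\delta_o$. If $T'$ is obtained from $T$ by adding the edge $(x,y)$, then
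$$\pi(T)\lambda_{xy}=\pi(T')\delta_y .$$
Also $\pi(\emptyset)\cdot1=\pi(\{o\})\delta_o$. These pairs account for all transitions, so $\pi$ is reversible and hence invariant.

An invariant measure is proportional to the mean occupation times during one cycle from $\emptyset$ back to $\emptyset$. The mean time spent at $\emptyset$ is $1=\pi(\emptyset)$. So the chain started from $\{o\}$ spends mean time exactly $\pi(T)$ at $T$ before it reaches $\emptyset$.

(a) Summing over $T$ bounds the mean extinction time of $\xi^\Lambda$ by $\delta_o^{-1}\sum_Tw(T)$. Infection paths are finite, so these extinction times increase to $\tau_o$ as $\Lambda\uparrow V$.

(b) Let $\Lambda$ be the ball of radius $n$ around $o$. A tree with $n$ edges has at most $n$ deletable vertices. So the mean number of jumps from $n$ edges to $n-1$ edges, before reaching $\emptyset$, is at most $n\,t_n(o)\lambda^n$. If there is no such jump, the tree never has $n$ edges. The infection then never reaches distance $n$, so it coincides with $\xi^\Lambda$ and dies out. ∎

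## 3. Direct applications

We will use the following identity. For a nonnegative function $f$ on trees with $n$ edges rooted at $o$,
$$\sum_Tf(T)=\frac1{n!}\sum_{\mathsf t}\ \sum_{x_1,\dots,x_n}f\big(\mathsf t(o,x_1,\dots,x_n)\big).\tag{3}$$
Here $\mathsf t$ ranges over trees on $\{0,\dots,n\}$, the $x_i$ are distinct vertices other than $x_0=o$, and $\mathsf t(x_0,\dots,x_n)$ is the image of $\mathsf t$ under $i\mapsto x_i$.

**Proof of Theorem 2.** A given tree is present with probability $\prod p_{xy}$, the product being over its edges. In (3), drop distinctness and sum out the $x_i$ one leaf at a time. Each sum contributes at most $m$. Cayley's formula gives
$$\mathbb Et_n(o)\le\frac{(n+1)^{n-1}}{n!}\,m^n.\tag{4}$$
In the Poisson case the Mecke formula replaces the sums by integrals, with the same result. Now apply Theorem 1(a) and the classical identity $\sum_{n\ge0}(n+1)^{n-1}e^{-n}/n!=e$. ∎

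An *animal* is a finite connected subset of the nearest-neighbour lattice $\mathbb Z^d$.

**Proof of Theorem 5(a).** Let $M_n$ be the maximum of $\sum_{x\in\mathcal A}X_x$ over animals $\mathcal A\ni0$ with $n$ sites. Martin [M] proved that, for i.i.d. nonnegative weights satisfying our integral condition, $M_n/n$ converges almost surely to a finite constant. For $d=1$ the law of large numbers gives this. Call the constant $b$.

Every lattice tree rooted at $0$ with $n$ edges has $w(T)\le\lambda^ne^{M_{n+1}}$. By (4) with $m=2d$, there are at most $e(2de)^n$ such trees. So $\sum_Tw(T)<\infty$ almost surely if $\lambda<1/(2de^{1+b})$. Theorem 1(a) and translation invariance finish the proof. ∎

Only the linear growth of $M_n$ was used. Any weaker condition for linear growth (see [S]) can replace Martin's.

**Proof of Theorem 6(a).** Consider rooted planar maps decorated by a subtree with $n$ edges that contains the root edge. Cutting along the tree gives a bijection to pairs consisting of a plane tree with $n$ edges and a map with a simple boundary of length $2n$. The inner faces are preserved [FS, Theorem 1.1 and §3.1]. The number of plane trees is $\mathrm{Cat}_n\le4^n$.

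The number of quadrangulations with $f$ inner faces and a simple boundary of length $2n$ is [BG]
$$q_{f,n}=3^{f-n}\frac{(3n)!\,(2f+n-1)!}{n!\,(2n-1)!\,(f-n+1)!\,(f+2n)!},$$
and $q_{f,1}$ counts rooted quadrangulations. So in a uniform quadrangulation with $f$ faces, the mean number of $n$-edge subtrees through the root edge is
$$\mathrm{Cat}_n\frac{q_{f,n}}{q_{f,1}}\ \xrightarrow[f\to\infty]{}\ \mathrm{Cat}_n\Big(\frac23\Big)^{n-1}\frac n3\binom{3n}{n}\le n\,18^n.$$

The number of type I triangulations of the $p$-gon with $v$ inner vertices is asymptotic to $C(p)(12\sqrt3)^vv^{-5/2}$, where $C(p)=O(\sqrt p\,12^p)$. Rooted triangulations with $v$ vertices correspond to triangulations of the $1$-gon with $v-1$ inner vertices [CL, §2.1]. Cutting along the tree leaves $v-n-1$ inner vertices. So the corresponding mean tends to
$$\mathrm{Cat}_n\,(12\sqrt3)^{-n}\,C(2n)/C(1)=O\big(\sqrt n\,(16\sqrt3)^n\big).$$

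By Fatou's lemma these bounds pass to the local limits. For $\lambda$ below the stated values, the generating function of subtrees through the root edge is therefore almost surely finite. The law of the map is invariant under turning the root edge about the root vertex. So the same holds for each of the finitely many edges at that vertex, and Theorem 1(a) applies. ∎

**Proof of Theorem 6(b).** Let $W_n$ be the largest weight of a part meeting the ball of radius $n$ around $o$. If $W_{n+1}>W_n$, two distinct parts with these weights are within distance $2n+1$, so $W_n\le2n+1$. Either this happens infinitely often or $(W_n)$ is bounded. In both cases $W_n\le2n+1$ for infinitely many $n$.

Fix such an $n$ and a subtree with $n$ edges containing $o$. It is covered by a walk of length $2n$, so it meets at most $1+2n2^{-j\alpha}$ parts with weight in $[2^j,2^{j+1})$. The $G$-degrees of its vertices therefore sum to at most
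$$\Delta(n+1)+\sum_{j\ge0:\,2^j\le2n+1}2^{j+1}\big(1+2n2^{-j\alpha}\big)\le Cn.$$
Explore the subtree breadth first. At each vertex, record one bit for each incident edge of $G$, saying whether that edge is in the subtree. The record determines the subtree, so $t_n(o)\le2^{Cn+1}$. Apply Theorem 1(b). ∎

## 4. Spatial graphs: extinction

With power-law degrees, $\mathbb Et_n(0)$ is infinite for large $n$. We therefore bound $t_n(0)$ almost surely.

### Proof of Theorem 3

Write vol for counting or Lebesgue measure, according to the vertex set. In both cases $\operatorname{vol}(A_r)\le(4r)^d$. In the Poisson case, expected sums over vertices are computed with the Mecke formula. The *site* of a vertex $x$ is $\lfloor x\rfloor\in\mathbb Z^d$.

A *fan* of scale $r$ consists of a centre $x$ and a nonempty set $Y$ of its neighbours in $x+A_r$. Its *size* is $s_r(|Y|)$, where $|Y|$ is the cardinality of $Y$ and
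$$s_r(k)=r\min(k,r^d)^{1-1/d}.$$
Thus $r\le s_r(k)\le\min(r^d,rk)$ for $k\ge1$.

Given a tree $T$ rooted at $0$, split the children of each vertex into fans according to scale. Let $S(T)$ be the total size of these fans. This depends only on the positions of the vertices, so $S(T)$ is defined even if the edges of $T$ are not present in the graph.

Step 1 shows that only exponentially many trees have $S(T)=O(n)$. Steps 2–5 show that every large subtree of the graph has this property.

**Step 1. There are constants $b,Q$ such that $\mathbb E\sum_Te^{-bS(T)}\le Q^{n+1}$.** The sum is over all trees on the vertex set with $n$ edges and root $0$, whether present or not.

Use (3) and change variables to the displacements from parents to children. At most $n!/\prod_ic_i!$ labelled trees have given numbers of children $c_0,\dots,c_n$. Summing freely over the $c_i$ gives the bound with
$$Q=\prod_r\Big(1+\sum_{k\ge1}\frac{(4r)^{dk}}{k!}e^{-bs_r(k)}\Big).$$
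For $k\le r^d$, put $z=rk^{-1/d}\ge1$. Then
$$\frac{(4r)^{dk}}{k!}\le e^{k(1+d\log4z)}\le e^{(1+4d)kz}=e^{(1+4d)s_r(k)}.$$
The terms with $k>r^d$ sum to at most $e^{(4^d-b)r^d}$. For large $b$ the inner sum is thus at most $(r^d+1)e^{-r}$, and $Q<\infty$.

**Step 2. The sites of a fan of size $s$ lie in an animal with at most $C_1s$ sites, where $C_1=2(5^d+d)$.**

This is the classical shortest-network bound [F]. The sites lie in the cube of radius $2r$ around the site of the centre. If $|Y|\ge r^d$, take the whole cube.

Otherwise put $k=|Y|$, and take a grid of mesh $\ell=\lceil rk^{-1/d}\rceil$ in this cube, through its centre. The grid has at most $5^dk$ points. Connect them by a spanning tree of segments of length $\ell$. Join each site of $Y$ to the grid by a path of length at most $d\ell$. The result has at most $(5^d+d)k\ell\le C_1s$ sites.

In Steps 3 and 4 we consider only fans of the graph that do not contain the origin.

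**Step 3. There is $\theta<1$ such that, almost surely, for all large $N$ every fan centred in $[-N,N]^d$ has size at most $N^\theta$.**

By (1) and Markov's inequality, a given vertex is the centre of a fan of size greater than $t\ge1$ with probability at most
$$\sum_{r:\,r^d>t}\mathbb P\big(r^dD_r^{d-1}>t^d\big)\le Ct^{-d-a/d}.$$
Choose $\theta<1$ with $\theta(d+a/d)>d$. The number of vertices $x$ that centre a fan larger than $\max(1,|x|)^\theta$ then has finite mean. Each of these vertices has finite degree, by (1). The claim follows.

**Step 4. An animal contains few centres of disjoint fans.**

Let $R$ be a large constant, to be fixed in Step 5. For $r\ge R$ and a power of two $k\le r^d$, say that a fan of scale $r$ has *class* $(r,k)$ if $k\le\min(|Y|,r^d)<2k$. Its size then lies between $s_r(k)$ and $2s_r(k)$. Put
$$p=p_{r,k}=C_0r^{-d-a}k^{1-d},\qquad\text{so that}\qquad s_r(k)\,p^{1/d}=C_0^{1/d}r^{-a/d}.\tag{5}$$
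We take $R$ large enough that $p\le1$. Call a set of vertices *good* for this class if its members are the centres of pairwise vertex-disjoint fans of the class.

We claim that, almost surely, the following holds for all large $N$ and all classes with $R\le r\le N$. If the sites of a good set $F$ lie in an animal that contains $0$ and has at most $N$ sites, then
$$|F|\le C_2\big(Np^{1/d}+\log N\big),\tag{6}$$
where $C_2$ depends only on $d$.

First we count good sets of $j$ vertices in a deterministic region $B$. For each member $x$ of such a set, choose a $(d-1)$-tuple of neighbours in $x+A_r$, with repetitions allowed. There are at least $k^{(d-1)j}$ choices for which the $j$ resulting stars are vertex-disjoint.

Edges within disjoint vertex sets are independent. So the expected number of such choices, summed over all $j$-sets of vertices in $B$, is at most $(\operatorname{vol}(B)\,\mathbb ED_r^{d-1})^j/j!$. Dividing by $k^{(d-1)j}$ gives
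$$\mathbb P(B\text{ contains a good set of }j\text{ vertices})\le\frac{(p\operatorname{vol}B)^j}{j!}.\tag{7}$$

Next we use the covering argument of [CGGK]. Put $\ell=\lfloor p^{-1/d}\rfloor$ and $h=\lfloor2N/\ell\rfloor+1\le4Np^{1/d}+1$. An animal as above is covered by a lattice walk $z_0=0,z_1,\dots,z_{2N}$, which may pause. Record the points $\ell\lfloor z_{i\ell}/\ell\rfloor$ for $0\le i<h$. There are at most $3^{dh}$ possible records.

Let $B$ be the union of the cubes of radius $2\ell$ around the recorded points. It contains every vertex whose site is in the animal, and $p\operatorname{vol}B\le5^dh$. By (7), the probability that some such $B$ contains a good set of $j$ vertices is at most
$$3^{dh}\frac{(5^dh)^j}{j!}\le3^{dh}\exp\big(e5^dh-j\big).$$
This is at most $N^{-2}$ for $j=\lceil(d\log3+e5^d)h+2\log N\rceil$. Subsets of good sets are good, and there are $O(\log^2N)$ classes with $r\le N$. The Borel–Cantelli lemma gives (6).

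**Step 5. Almost surely, for all large $n$, every subtree $T\ni0$ of the graph with $n$ edges has $S(T)\le2Rn$.**

Suppose that $S(T)>2Rn$. Put $N=\lceil C_1S(T)\rceil$, so that $n\le N\le2C_1S(T)$. The animals given by Step 2 for the fans of $T$ have a connected union. This union has at most $N$ sites and contains all sites of $T$. We bound the contributions to $S(T)$ in three groups.

- Fans of scale less than $R$ contribute at most $Rn<S(T)/2$.
- Fans centred at the origin contribute at most a finite random constant that does not depend on $T$.
- The remaining fans avoid the origin. Sort them by class and by the parity of the depth of their centre in $T$. Fans with the same class and parity are vertex-disjoint, so their centres form a good set.

By Step 3, (5) and (6), the third group contributes at most
$$\sum_{(r,k):\ r\ge R,\ s_r(k)\le N^\theta}4s_r(k)\,C_2\big(Np_{r,k}^{1/d}+\log N\big)\le CN\sum_{r\ge R}r^{-a/d}\log(2r)+CN^\theta\log^3N.$$
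Here $r$ runs over powers of two, and $C$ does not depend on $R$. Fix $R$ so that the first term is at most $N/(8C_1)$. For large $n$, the second and third groups together then contribute at most $N/(4C_1)\le S(T)/2$. The three groups sum to less than $S(T)$, a contradiction.

**Conclusion.** By Step 1 and Borel–Cantelli, $\sum_Te^{-bS(T)}\le n^2Q^{n+1}$ for all large $n$. With Step 5 this gives $t_n(0)\le n^2Q^{n+1}e^{2bRn}$ for all large $n$. By Theorem 1, the infection started from the origin dies out if $\lambda<Q^{-1}e^{-2bR}$. This constant is deterministic, so by stationarity the conclusion holds for every starting vertex. ∎

### Proof of Theorem 4(a)

We verify (1). Given $U_0=u$, the variable $D_r$ is either Poisson or a sum of independent Bernoulli variables. If $\mu_r(u)$ is its mean, then
$$\mathbb E[D_r^{d-1}\mid U_0=u]\le C\big(\mu_r(u)+\mu_r(u)^{d-1}\big).$$
It therefore suffices to show, for $j\in\{1,d-1\}$, that $\int_0^1\mu_r(u)^j\,du\le Cr^{-d-a}$ for some $a>0$.

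Since $\varphi\le1$, the upper bound in (2) also holds with any $\kappa\in(0,\alpha]$ in place of $\alpha$. If $\kappa\gamma<1$, splitting the integral at $v=u$ gives
$$\mu_r(u)\le Cr^{d(1-\kappa)}\int_0^1g(u,v)^\kappa\,dv\le Cr^{d(1-\kappa)}\big(u^{-\kappa\gamma}+u^{1-\kappa(\gamma+\gamma')}\big)\log\frac eu.$$
The $j$-th power of the right side is integrable in $u$ provided that
$$j\kappa\gamma<1\qquad\text{and}\qquad j\big(\kappa(\gamma+\gamma')-1\big)<1.$$
At $\kappa=1+1/j$ these conditions read $(j+1)\gamma<1$ and $\gamma+\gamma'<1$. Both hold, and $1+1/j\le2<\alpha$. So we may take $\kappa$ slightly larger than $1+1/j$. The resulting power of $r$ is $-dj(\kappa-1)<-d$, as required. ∎

## 5. Survival at and beyond the threshold

We prove Theorems 4(b) and 5(b) together. By monotonicity it suffices to prove survival for each fixed small $\lambda>0$. In both models the law of the environment is invariant under lattice translations and symmetries, and its restrictions to disjoint sets are independent.

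Given the environment, let $q_B(x,y,t)$ be the probability that the process restricted to $B$ and started from $x$ infects $y$ by time $t$. The strong Markov property gives
$$q_{B\cup B'}(x,z,t+t')\ge q_B(x,y,t)\,q_{B'}(y,z,t').\tag{8}$$
There is $K=K(\lambda)\ge1$ such that any edge is crossed within time $1$ with probability at least $e^{-K}$. So a lattice path with $l$ steps is crossed within time $l$ with probability at least $e^{-Kl}$.

### Hubs

Let $k$ be a large integer and put $\Theta=e^k$. We define *hubs* $x$, each with a set $H\ni x$ whose other points are neighbours of $x$ within distance $k$. The process restricted to $H$ and started from $x$ will survive until time $2\Theta$ with probability at least $1-\varepsilon_k^2$, for a deterministic sequence $\varepsilon_k\to0$.

- In Theorem 5(b), $x$ is a hub if $\delta_x\le e^{-2k}$, and $H=\{x\}$.
- In Theorem 4(b), $x$ is a hub if it has at least $bk$ neighbours within distance $k$, and $H$ consists of $x$ and these neighbours. On a star with $l$ leaves, the process started from the centre survives for time $e^{c(\lambda)l}$ with probability tending to $1$ as $l\to\infty$ [BBCS]. So a large $b=b(\lambda)$ works.

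There are $c_0>0$ and an infinite set of integers $k$ along which, for every fixed $A>0$,
$$\mathbb P\big(\text{a given cube of side }\lfloor Ak\rfloor\text{ contains a hub}\big)\ge1-e^{-c_0A^d}-o(1).\tag{9}$$

In the first model this follows from the tail assumption and independence. In the second, the right side of (9) bounds from below the probability that the cube contains some $x$ with $U_x\le c_0k^{-d}$. For such an $x$ we have $g(U_x,\cdot)\ge c_0^{-1/d}k$, because $\gamma\ge1/d$. Given the marks, each site $y$ with $|y-x|^d\le c\,c_0^{-1/d}k$ is joined to $x$ independently with probability at least $c$. If $c_0$ is small, $x$ is therefore a hub with probability tending to $1$.

From now on $k\to\infty$ along this set.

Call a subset of $H$ *robust* if the process on $H$ started from it survives until time $\Theta$ with probability at least $1-\varepsilon_k$. The set $\{x\}$ is robust, and so is any subset of $H$ containing a robust set. By the Markov property and Markov's inequality, for each $s\le\Theta$,
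$$P\big(\text{the process on }H\text{ started from }x\text{ is robust at time }s\big)\ge1-\varepsilon_k.\tag{10}$$

Now start the process on $B\supset H$ from a robust set. Fix $y$ and $t$, and put $q=e^{-K}q_B(x,y,t)$ and $I=\lfloor\Theta/(t+1)\rfloor$. The probability $P_y$ that $y$ is infected by time $\Theta$ satisfies
$$P_y\ge(1-\varepsilon_k)\frac{Iq}{1+Iq}.\tag{11}$$
To see this, consider a time $i(t+1)$ with $0\le i<I$. With probability at least $1-\varepsilon_k-P_y$, some point of $H$ is infected at that time and $y$ has not yet been infected. Conditionally on this, $y$ is infected during the next $t+1$ time units with probability at least $q$. The resulting events are disjoint for different $i$. Hence $P_y\ge Iq(1-\varepsilon_k-P_y)$, which is (11).

### Transmission has zero exponential cost

Define
$$\nu=\inf\frac1n\,\mathbb E\big[-\log q_B(0,ne_1,t)\big]\in[0,K].$$
The infimum is over $n\ge1$, $t\ge n$, and finite sets $B$ containing the segment from $0$ to $ne_1$.

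Given $\eta>0$, use (8) to chain translates of a nearly optimal choice. Their costs are bounded, stationary and finitely dependent. By the law of large numbers there is $M=M(\eta)$ such that, with probability tending to $1$ as $n\to\infty$,
$$q_{B_n}(0,ne_1,Mn)\ge e^{-(\nu+\eta)n},\tag{12}$$
where $B_n$ is the $M$-neighbourhood of the segment.

**We claim that $\nu=0$.** Suppose not, and put $n=\lceil k/\nu\rceil$ and $B=B_n\cup[-2k,2k]^d$. By (9), for large $k$ there is a hub $x$ within lattice distance $k/(4K)$ of $0$ with probability at least some $p_0>0$. The constant $p_0$ does not depend on $\eta$.

If such a hub exists and (12) holds, then going from $x$ through $0$ gives
$$q_B(x,ne_1,k+Mn)\ge e^{-k/4-(\nu+\eta)n}.$$
In (11) we then have $Iq\ge\exp\big(3k/4-(\nu+\eta)n-o(k)\big)$. This lower bound is less than $1$, since $\nu n\ge k$. Going first from $0$ to $x$ and then using (11), we obtain
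$$-\log q_B(0,ne_1,k+\Theta)\le(\nu+\eta)n-k/2+o(k).$$
The left side is at most $(\nu+\eta)n$ whenever (12) holds, and it is always at most $Kn$. Taking expectations and using the definition of $\nu$,
$$\nu n\le(\nu+\eta)n-p_0k/2+o(k).$$
Thus $\eta\ge p_0\nu/2$ for every $\eta>0$, a contradiction.

### Block construction

Fix a large integer $A$ and tile $\mathbb Z^d$ by cubes of side $Ak$. For a tile $Q$, let $Q'$ and $Q''$ be the concentric cubes made of $3^d$ and $5^d$ tiles. Call $Q$ *good* if it contains a hub and
$$q_{Q''}(x,y,k^2)\ge e^{-k/2}\qquad\text{for all }x,y\in Q'.\tag{13}$$

Condition (13) has probability tending to $1$. To see this, take a grid of mesh $\lfloor k/(8dK)\rfloor$ in $Q'$. Its number of segments is bounded by some $N_0$ independent of $k$. With probability tending to $1$, (12) holds with $\nu=0$ and $\eta=1/(4N_0)$ along every segment, in both directions. Measured by $-\log q$, reaching the grid from $x$ costs at most $k/8$, crossing the grid costs at most $k/4$, and reaching $y$ costs at most $k/8$. The total time is $O(k)$.

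Goodness of $Q$ depends only on the environment in $Q''$. By (9), its probability is as close to $1$ as we wish when $A$ and then $k$ are large. We now use the theorem of [LSS]: events with a dependency graph of bounded degree, and with probabilities close enough to $1$, dominate independent events of any prescribed probability less than $1$.

Since $d\ge2$, there is almost surely an infinite self-avoiding path $Q_0,Q_1,\dots$ of adjacent good tiles. Fix the environment and choose hubs $x_i\in Q_i$, with sets $H_i$. Note that $x_{i\pm1}\in Q_i'$ and $H_{i\pm1}\subset Q_i''$. For $i=0$ we ignore the index $i-1$.

Start the contact process from $x_0$. Suppose the infected subset of $H_i$ is robust at time $j\Theta$. Run the process from that subset, restricted to $Q''_i$, until time $(j+1)\Theta$. By (11) and (13), it infects both $x_{i-1}$ and $x_{i+1}$ with probability $1-o(1)$. By (10) and the strong Markov property, with probability $1-o(1)$ it ends with robust subsets of both $H_{i-1}$ and $H_{i+1}$.

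Declare $(i,j)$ open if this last event happens, or if the infected subset of $H_i$ was not robust at time $j\Theta$. Given the past up to time $j\Theta$, each $(i,j)$ is open with probability $1-o(1)$, uniformly. The dependency graph of these events has degree at most $9^d$.

Applying [LSS] at each time step shows that, for large $k$, the open sites dominate supercritical oriented site percolation on $\mathbb N_0\times\mathbb N_0$ with steps $(i,j)\to(i\pm1,j+1)$. An infinite open path from $(0,0)$ has positive probability, and it forces the infection to survive. Since $\lambda>0$ was arbitrarily small, $\lambda_c=0$ almost surely. ∎
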